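\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bottom=3cm, top=3cm, left=3.5cm, right=3.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Heis}{\mathbb{H}}
\newcommand{\distr}{\mathcal{D}}
\newcommand{\sdistr}{\mathcal{F}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\mathrm d}}
\newcommand{\db}{{\mathrm d}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\ee}{{\mathrm e}}
\newcommand{\pt}{\partial}
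\newcommand{\dive}{\operatorname{div}}
\newcommand{\dil}{\operatorname{dil}}

\title[Failure of the Michael--Simon inequality]{Failure of the
  Michael--Simon inequality for hypersurfaces in sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that the Michael--Simon Sobolev inequality fails for
  hypersurfaces in the Heisenberg group $\Heis^n$ for every $n\geq 2$.
  We construct compact embedded minimal hypersurfaces without
  characteristic points which lie in a fixed bounded set, have horizontal
  area of order $k$, and whose boundaries have horizontal measure
  $O(\sqrt{k}\log k)$. We also show that the intrinsic sub-Laplacian of a
  minimal hypersurface in a fixed bounded set can have an arbitrarily small
  first Dirichlet eigenvalue. The same construction disproves the Euclidean
  isoperimetric inequality for minimal hypersurfaces in the Riemannian
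  Heisenberg groups, and it shows that a Carnot group supports a
  Michael--Simon inequality only if it is abelian.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The Sobolev inequality of Michael and Simon~\cite{MS} and
Allard~\cite{All} holds on all submanifolds of Euclidean space with a
dimensional constant, the geometry entering only through the mean
curvature. It contains the isoperimetric inequality for minimal
hypersurfaces, whose sharp form is due to Brendle~\cite{Bre}. Hoffman and
Spruck~\cite{HS} extend it to Riemannian manifolds under a smallness
assumption on the volume.

A calculus on hypersurfaces in Carnot groups is developed by Danielli,
Garofalo and Nhieu~\cite{DGN07}, who in~\cite{DGN10} prove a monotonicity
formula for a class of minimal surfaces in $\Heis^1$.
Montefalcone~\cite{Mon10,Mon13} derives isoperimetric and Sobolev-type
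inequalities on hypersurfaces in Carnot groups. In the forms known to us,
these contain additional terms, which involve the ratio between the vertical
and the horizontal part of the normal. More recently, Fogagnolo, Pinamonti
and Verzellesi~\cite{FPV} study the total mean curvature of surfaces in
$\Heis^1$, and Chen, Kao and Lien~\cite{CKLa,CKLb} obtain the sharp
isoperimetric inequality for sets in the ambient group $\Heis^n$.

To our knowledge, it has remained open whether the Michael--Simon inequality
itself holds in $\Heis^n$ for $n\geq 2$, even for minimal hypersurfaces. For
$n=1$, it fails for an elementary reason, as the horizontal directions
tangent to a surface only form a line field. For $n\geq 2$, there is evidence
in its favour. Barilari and Habermann~\cite{BH} show that these directions
form a quasi-contact structure, which is bracket generating.
Young~\cite{You} shows that large cycles of dimension $2n-1$ admit fillings
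with exactly the isoperimetric exponent which the inequality predicts.

In this article, we answer the question in the negative, in all Heisenberg
groups and in all other non-abelian Carnot groups.

\medskip

Let $(M,\distr,g)$ be a sub-Riemannian manifold, where $\distr$ has constant
rank and is bracket generating. Let $\nabla$ be its horizontal gradient and
let $\Omega$ be a smooth volume form. All hypersurfaces are smooth, embedded
and two-sided. If a hypersurface $S$ is locally given as $\{u=0\}$ with
$\db u\neq 0$, its characteristic points are the zeros of $\nabla u$ on $S$.
Away from these, the normal, the volume form and the mean curvature of $S$
are
\begin{equation}\label{eq:defs}
  N=\frac{\nabla u}{|\nabla u|}\;,\qquad
  \mu=\iota_N\Omega\;,\qquad
  H=\dive_\Omega\left(\frac{\nabla u}{|\nabla u|}\right)\;.
\end{equation}
We regard $\mu$ as a measure which gives no mass to the characteristic set,
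and we call $S$ minimal if $H=0$. The gradient $\nabla_Sf$ is the orthogonal
projection of $\nabla f$ onto $\sdistr=\distr\cap TS$. As in~\cite{BH}, the
intrinsic sub-Laplacian is $\Delta=\dive_\mu\nabla_S$. In this notation, the
coarea formula reads
\begin{equation}\label{eq:coarea}
  \int_M h\,|\nabla u|\,\Omega=\int_\R\int_{\{u=a\}}h\dd\mu\dd a
  \qquad\text{for Borel functions }h\geq 0\;.
\end{equation}
Suppose that $S$ has no characteristic points. Repeating the construction of
$\mu$ inside $(S,\sdistr,g)$ with the volume form $\mu$ yields a measure
$\sigma$ on the boundary of any smooth domain in $S$. For
$f\in C_c^\infty(S)$, we then have
\begin{equation}\label{eq:coareaS}
  \int_S|\nabla_Sf|\dd\mu=\int_\R\sigma(\{f=a\})\dd a\;.
\end{equation}

\begin{definition}
  A Carnot group of homogeneous dimension $Q\geq 3$, equipped with a Haar
  volume form, supports a Michael--Simon inequality if there is a constant
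  $C$ such that, for all hypersurfaces $S$ without characteristic points and
  all $f\in C_c^\infty(S)$,
  \begin{equation}\label{eq:MS}
    \left(\int_S|f|^{\frac{Q-1}{Q-2}}\dd\mu\right)^{\frac{Q-2}{Q-1}}
    \leq C\int_S\left(|\nabla_Sf|+|H||f|\right)\db\mu\;.
  \end{equation}
\end{definition}
The exponent is dictated by the dilations. Excluding characteristic points
only weakens the property.

\subsection{Hypersurfaces in Heisenberg groups}
We write $\Heis^n=\CC^n\times\R$ with coordinates $(z,t)$, where
$z_j=x_j+\ii y_j$, and we use the contact form
\begin{displaymath}
  \omega=\frac12\sum_{j=1}^n\left(x_j\dd y_j-y_j\dd x_j\right)-\db t\;,
\end{displaymath}
the inner product $g=|\db z|^2$ on $\ker\omega$ and Lebesgue measure. Here
$Q=2n+2$. We set $B_R=\{|z|<R,\ |t|<R^2\}$.

\begin{theorem}\label{thm:main}
  Let $n\geq 2$. There are constants $c,C>0$ and, for all sufficiently large
  integers $k$, minimal hypersurfaces $S_k\subset B_1\subset\Heis^n$ without
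  characteristic points which have the following properties.
  \begin{enumerate}
  \item[(i)] There is a compact domain $D_k\subset S_k$ with smooth boundary
    such that
    \begin{displaymath}
      ck\leq\mu(D_k)\leq Ck\quad\text{and}\quad
      \sigma(\pt D_k)\leq C\sqrt{k}\log k\;.
    \end{displaymath}
  \item[(ii)] If $1\leq p<\frac{4n}{2n+1}$ and
    $\frac1{p^\ast}=\frac1p-\frac1{2n+1}$, then
    \begin{displaymath}
      \inf_{f\in C_c^\infty(S_k)\setminus\{0\}}
      \frac{\|\nabla_{S_k}f\|_{L^p(\mu)}}{\|f\|_{L^{p^\ast}(\mu)}}\to 0
      \quad\text{as}\quad k\to\infty\;.
    \end{displaymath}
  \item[(iii)] The bottom of the Dirichlet spectrum of $-\Delta$ on $S_k$ is
    at most $C/\log k$.
  \end{enumerate}
\end{theorem}

Part~(ii) with $p=1$ disproves~\eqref{eq:MS}. Part~(i) rules out every
inequality of the form $\mu(D)^\gamma\leq C\sigma(\pt D)$ with
$\gamma>\frac12$ for minimal hypersurfaces in $B_1$, including the linear
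one. Part~(iii) contrasts with the lower bound of Cheng, Li and
Yau~\cite{CLY} for minimal submanifolds of a Euclidean ball. The failure also
occurs in the absence of a boundary.

\begin{theorem}\label{thm:closed}
  Let $n\geq 2$. There are $c,C>0$ and, for all sufficiently large $k$,
  closed hypersurfaces $S_k'\subset B_1\subset\Heis^n$ such that
  \begin{displaymath}
    \mu(S_k')\geq ck\quad\text{and}\quad
    \int_{S_k'}|H|\dd\mu\leq C\sqrt{k}\log k\;.
  \end{displaymath}
\end{theorem}

Consequently, there is no constant $C$ for which the monotonicity inequality
\begin{equation}\label{eq:mono}
  \frac{\mu(S\cap B_r)}{r^{2n+1}}\leq C\,\frac{\mu(S\cap B_R)}{R^{2n+1}}
  +C\int_r^R\frac{1}{s^{2n+1}}\int_{S\cap B_s}|H|\dd\mu\dd s
\end{equation}
holds for all closed hypersurfaces and all $0<r<R$. Indeed, we can take
$S=S_k'$ and $r=1$, and let $R\to\infty$.

The construction has parallels with two ideas from~\cite{BH}. The first is that the
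density of $\mu$ vanishes to first order at the characteristic points of the
model hypersurfaces, which raises the order of the radial Bessel process by
one. Along a characteristic set of codimension one, the same gain gives a
Bessel process of order two, and the hypersurface can be cut there at no
cost. For $n\geq 2$, no hypersurface has such a characteristic set. We show
that a sequence of minimal hypersurfaces can nevertheless imitate one. After
division by $k$, the distribution of $r=|z|$ under $\mu$ on $S_k$ converges to
a multiple of
\begin{displaymath}
  (1-r^2)\,r^{2n-2}\dd r\;,
\end{displaymath}
which corresponds to Bessel order $2n-1$ at $r=0$ and order two at $r=1$.

The second idea is the Riemannian approximation along the Reeb vector field.
We find that the quotient of $\Heis^n$ by a screw motion is foliated by the
Riemannian approximations of the sub-Riemannian sphere $S^{2n-1}$, with
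parameter $|1-r^2|$. This explains the factor $1-r^2$ above and makes the
classical regularity theory available.

\subsection{Riemannian approximations and general sub-Riemannian manifolds}
Our estimates are uniform in the Riemannian approximations
$\overline g^\eps=g\oplus\eps^{-2}\,\omega\otimes\omega$ of $\Heis^n$. Since
these metrics are all homothetic, we obtain a result at large scales for the
left-invariant metric $\overline g^1$. We write $|D|$ and $|\pt D|$ for
Riemannian volumes.

\begin{theorem}\label{thm:riem}
  Let $n\geq 2$ and $R\geq 1$. Every compact minimal hypersurface
  $D\subset B_R$ with boundary in $(\Heis^n,\overline g^1)$ satisfies
  $|D|\leq R^2|\pt D|$. There are $c,C>0$ such that, for all sufficiently
  large $R$, one of these hypersurfaces satisfies
  \begin{displaymath}
    0<cR^2|\pt D|\leq|D|\leq CR^{2n+3}(\log R)^2\;.
  \end{displaymath}
  In particular, the quotient $|D|^{\frac{2n-1}{2n}}/|\pt D|$ is unbounded.
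\end{theorem}

Finally, the phenomenon is not specific to Heisenberg groups.

\begin{theorem}\label{thm:carnot}
  A Carnot group with $Q\geq 3$ supports a Michael--Simon inequality if and
  only if it is abelian. In the non-abelian case, \eqref{eq:MS} already fails
  for minimal hypersurfaces.

  Moreover, let $(M,\distr,g)$ be a sub-Riemannian manifold with
  $\distr\neq TM$ and a smooth volume form. Let $U\subset M$ be a non-empty
  open set on which the growth vector is constant, and let $Q$ be its
  Hausdorff dimension. Then there is no $C$ such that~\eqref{eq:MS} holds for
  all hypersurfaces $S\subset U$ without characteristic points, even if $|H|$
  is replaced by $1+|H|$.
\end{theorem}

The second part applies to every non-empty open subset of every contact
sub-Riemannian manifold.

\subsection*{Organisation of the article}
In Section~\ref{sec:screw}, we reduce the geometry of hypersurfaces invariant
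under a screw motion to a Riemannian problem, and we illustrate the mechanism
with the helicoid. In Section~\ref{sec:min}, we construct the minimal
hypersurfaces and determine their area up to a logarithmic error. In
Section~\ref{sec:fail}, we deduce the four theorems.

\section{Hypersurfaces invariant under a screw motion}\label{sec:screw}
We treat the sub-Riemannian structure and its Riemannian approximations at
the same time. With Theorem~\ref{thm:carnot} in mind, we also fix a diagonal
matrix $\Lambda$ with entries $\lambda_1,\dots,\lambda_n>0$. Let
$\Heis_\Lambda$ be the Carnot group $\CC^n\times\R$ with orthonormal
horizontal frame
\begin{displaymath}
  X_j=\pt_{x_j}-\frac{\lambda_jy_j}{2}\,\pt_t\;,\qquad
  Y_j=\pt_{y_j}+\frac{\lambda_jx_j}{2}\,\pt_t\;.
\end{displaymath}
The identity matrix $\Lambda=I$ gives $\Heis^n$. For $\eps\in[0,1]$, let
$\nabla^\eps u$ be the gradient associated with the vector fields
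$X_j,Y_j,\eps\pt_t$. We identify it with its coefficients
\begin{displaymath}
  \nabla^\eps u=\left(\nabla_zu+\tfrac12(\pt_tu)\,\ii\Lambda z,\
    \eps\,\pt_tu\right)\in\CC^n\times\R\;.
\end{displaymath}
Using $\nabla^\eps$ and Lebesgue measure in the definitions of the
introduction, we obtain $N$, $H$, $\nabla_S$ and measures $\mu_\eps$,
$\sigma_\eps$, which again satisfy~\eqref{eq:coareaS}. For $\eps=0$, these are
the sub-Riemannian objects. For $\eps>0$, they are the Riemannian objects for
the metric $\overline g^\eps$ making $X_j,Y_j,\eps\pt_t$ orthonormal, except
that both measures are multiplied by $\eps$. From now on, the positive
constants $c$ and $C$ depend only on the group, and
$\langle\cdot,\cdot\rangle$ is the real Euclidean inner product.

The screw motions $(z,t)\mapsto(\ee^{2\ii s}z,t+s)$ are isometries for every
$\eps$. Setting $w=\ee^{-2\ii t}z$ gives global coordinates $(w,t)$ in which
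they are translations in $t$, and in which Lebesgue measure is $\db w\dd t$.
We introduce
\begin{displaymath}
  r=|w|\;,\qquad \rho=\langle\Lambda w,w\rangle^{1/2}\;,\qquad
  b=\sqrt{(1-\rho^2)^2+4\eps^2r^2}\;,
\end{displaymath}
and we work on $A=\{w\in\CC^n:0<\rho<1\}$. At a point $w\in A$, we set
$e=\ii w/r$ and split $\xi\in\CC^n$ orthogonally as $\xi=\xi_e\,e+\xi^\perp$.

If $u(z,t)=v(w)$ and $\xi$ is the Euclidean gradient of $v$, then
$\pt_tu=-2\langle\xi,\ii w\rangle$ and
\begin{equation}\label{eq:grad}
  \nabla^\eps u=\left(\ee^{2\ii t}\left(\xi-\langle\xi,\ii w\rangle\,
      \ii\Lambda w\right),\ -2\eps\langle\xi,\ii w\rangle\right)\;.
\end{equation}
The vector $\xi-\langle\xi,\ii w\rangle\,\ii\Lambda w$ has component
$(1-\rho^2)\xi_e$ along $e$, and its part orthogonal to $e$ is
\begin{displaymath}
  T\xi=\xi^\perp-r\,\xi_e\,(\ii\Lambda w)^\perp\;.
\end{displaymath}
Therefore, $|\nabla^\eps u|=F(w,\xi)$, where
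\begin{equation}\label{eq:F}
  F(w,\xi)^2=b^2\xi_e^2+|T\xi|^2\;.
\end{equation}
This quadratic form is positive definite on $A$, also for $\eps=0$. It is
invariant under $(w,\xi)\mapsto(\ee^{\ii\theta}w,\ee^{\ii\theta}\xi)$ and
satisfies $F(w,\xi)\leq C|\xi|$.

To a hypersurface $\Sigma\subset A$ with Euclidean unit normal $\nu$, we
associate
\begin{displaymath}
  S=\{(\ee^{2\ii t}w,t):w\in\Sigma,\ t\in\R\}\;,\qquad
  m=F(w,\nu)\,\Haus^{2n-1}|_\Sigma\;,\qquad
  \tau=\frac{|T\nu|}{F(w,\nu)}\;,
\end{displaymath}
where $\Haus^{2n-1}$ is Euclidean Hausdorff measure. If $\gamma$ is the
Riemannian metric on $A$ dual to $F^2$, then $m$ is the area measure of
$\Sigma$ for the conformal metric
\begin{displaymath}
  \widetilde\gamma=(\det\gamma)^{-\frac{1}{2n-1}}\,\gamma\;.
\end{displaymath}
Functions on $\Sigma$ are regarded as functions on $S$ which do not depend on
$t$. The next lemma is a version of the reduction of Hsiang and
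Lawson~\cite{HL}.

\begin{lemma}\label{lem:reduce}
  The hypersurface $S$ has no characteristic points, and
  $\mu_\eps=m\otimes\db t$. If $\Sigma$ is minimal in $(A,\widetilde\gamma)$,
  then $H=0$ on $S$. For $\phi\in C^1(\Sigma)$, the function
  $|\nabla_S\phi|$ does not depend on $t$ and is at most $C|\db\phi|$, where
  $|\db\phi|$ is the Euclidean norm. If $\Lambda=I$, then
  \begin{equation}\label{eq:gradt}
    |\nabla_St|\leq\eps+\tau+\frac{2\eps r}{b}\;.
  \end{equation}
\end{lemma}
\begin{proof}
  Let $v$ be a local defining function for $\Sigma$ with Euclidean gradient
  $\xi$, so that $u=v(w)$ defines $S$. Since~\eqref{eq:F} is positive definite
  for $\eps=0$, there are no characteristic points. Polarising the identity
  $|\nabla^\eps u|^2=F(w,\xi)^2$ and using the invariance of $N$, we see that
  in the coordinates $(w,t)$,
  \begin{displaymath}
    N=\pt_\xi F(w,\xi)\cdot\pt_w+a(w)\,\pt_t
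  \end{displaymath}
  for some function $a$. As $\pt_t$ is tangent to $S$ in these coordinates and
  $\langle\pt_\xi F(w,\nu),\nu\rangle=F(w,\nu)$, we get
  $\mu_\eps=m\otimes\db t$. We also get $H=\dive_w(\pt_\xi F(w,\xi))$. This is
  the Euler--Lagrange expression of the functional $m(\Sigma)$, and so it
  vanishes on $\Sigma$ if $\Sigma$ is minimal for $\widetilde\gamma$.

  The function $|\nabla_S\phi|$ does not depend on $t$ because the screw
  motions are isometries. Extending $\phi$ off $\Sigma$ with vanishing normal
  derivative gives $|\nabla_S\phi|\leq F(w,\db\phi)\leq C|\db\phi|$.

  For $\Lambda=I$, we have $\nabla^\eps t=\frac r2\,\hat e+(0,\eps)$ with the
  unit vector $\hat e=(\ii z/r,0)$. By~\eqref{eq:grad}, the part of $\hat e$
  tangent to $S$ has squared length
  \begin{displaymath}
    1-\langle N,\hat e\rangle^2
    =\tau^2+\frac{4\eps^2r^2\nu_e^2}{F(w,\nu)^2}
    \leq\tau^2+\frac{4\eps^2r^2}{b^2}\;.
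  \end{displaymath}
  Since $r<1$, this proves~\eqref{eq:gradt}.
\end{proof}

\begin{remark}
  Let $\eta=\langle\ii x,\db x\rangle$ be the standard contact form on the
  unit sphere $S^{2n-1}\subset\CC^n$, and let $g_0$ be the round metric
  restricted to $\ker\eta$. For $\Lambda=I$ and $\eps=0$,
  formula~\eqref{eq:F} says that
  \begin{displaymath}
    \gamma=\db r^2+r^2\left(g_0\oplus
      \frac{\eta\otimes\eta}{(1-r^2)^2}\right)\;.
  \end{displaymath}
  The metric in brackets is the Riemannian approximation of the
  sub-Riemannian sphere with parameter $1-r^2$.
\end{remark}

\begin{example}\label{ex:helicoid}
  Let $n=1$, $\Lambda=I$ and $\eps=0$, and consider the part of the helicoid
  given by $S=\{(x\ee^{2\ii t},t):-1<x<1,\ t\in\R\}$. Formula~\eqref{eq:grad}
  with $v=\operatorname{Im}w$ gives $\nabla u=(1-x^2)\,\ii\ee^{2\ii t}$ on $S$.
  The line field $\sdistr$ is spanned by the unit vector field $\pt_x$, along
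  which the coefficients of $N$ are constant. Hence, $S$ is minimal, and
  \begin{displaymath}
    \mu=m\otimes\db t\quad\text{with}\quad m=(1-x^2)\dd x\;,\qquad
    \Delta=\pt_x^2-\frac{2x}{1-x^2}\,\pt_x\;.
  \end{displaymath}
  Near the helices $x=\pm1$, which are characteristic for the full helicoid,
  $\Delta$ behaves like a Bessel operator of order two. For every small
  $\delta>0$, a standard cut-off function $\phi\in C_c^\infty(-1,1)$ which
  equals one on $[-1+\delta,1-\delta]$ satisfies
  $\int|\nabla_S\phi|\dd m\leq C\delta$. Moreover, $\nabla_St=0$. Thus, bounded
  pieces of $S$ can be cut out at arbitrarily small cost.
\end{example}

\section{Minimal hypersurfaces with many sheets}\label{sec:min}
We now construct substitutes for the helicoid in higher dimensions.
Throughout this section, $n\geq 2$, $\eps\in[0,1]$, and $k\geq 2$ is an
integer. A function on $A$ is called invariant if it is unchanged under the
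rotations $w\mapsto\ee^{\ii\theta}w$. We compare $m$ with the finite measure
\begin{displaymath}
  m_0=\frac{k}{\pi}\,\frac{b}{r}\dd w\quad\text{on }A\;.
\end{displaymath}

\begin{proposition}\label{prop:sigma}
  There is a minimal hypersurface $\Sigma$ in $(A,\widetilde\gamma)$ such
  that, for all invariant Borel functions $h\colon A\to[0,1]$,
  \begin{equation}\label{eq:density}
    \int h\dd m_0\leq\int h\dd m\leq\int h\dd m_0+C(\log k)^2\;,
  \end{equation}
  and such that
  \begin{equation}\label{eq:tilt}
    \int\tau^2\dd m\leq C(\log k)^2\;.
  \end{equation}
  Moreover, the restriction to $\Sigma$ of any compactly supported Lipschitz
  function $A\to[0,1]$ is a limit, in the Sobolev space $W^{1,2}(\Sigma)$ of
  the Euclidean metric, of functions in $C_c^\infty(\Sigma)$ with values in
  $[0,1]$.
\end{proposition}

We obtain $\Sigma$ by minimising area under a symmetry constraint. This
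amounts to minimising modulo two in the quotient of $A$ by a cyclic group.

\begin{definition}
  Let $\zeta=\ee^{\ii\pi/k}$. A set $E\subset A$ of locally finite perimeter
  in $A$ is admissible if $\zeta E=A\setminus E$ up to a null set. With
  $\pt^\ast E$ denoting its reduced boundary in $A$, its perimeter in
  $(A,\widetilde\gamma)$ is
  \begin{displaymath}
    \Per(E)=\int_{\pt^\ast E}F(w,\nu)\dd\Haus^{2n-1}\;.
  \end{displaymath}
\end{definition}

The boundary of an admissible set has to cross almost every orbit of the
rotations at least $2k$ times. This leads to the following lower bound.

\begin{lemma}\label{lem:lower}
  If $E$ is admissible and $h\geq 0$ is an invariant Borel function, then
  \begin{displaymath}
    \int h\dd m_0\leq\int_{\pt^\ast E}h\,b\,|\nu_e|\dd\Haus^{2n-1}\;.
  \end{displaymath}
\end{lemma}
\begin{proof}
  Both sides define Radon measures on the quotient of $A$ by the rotations.
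  We may therefore assume that $h$ is continuous with compact support. Let
  $\psi\in C_c^\infty(A)$ satisfy $|\psi|\leq hb/r$. Since the vector field
  $\ii w$ is divergence free, the Gauss--Green formula gives
  \begin{displaymath}
    \int_{\zeta E}\psi\dd w-\int_E\psi\dd w
    =\int_0^{\pi/k}\!\!\int_E
    \dive\left(\psi(\ee^{\ii\theta}w)\,\ii w\right)\db w\dd\theta
    \leq\frac{\pi}{k}\int_{\pt^\ast E}h\,b\,|\nu_e|\dd\Haus^{2n-1}\;.
  \end{displaymath}
  As $|\mathbf 1_{\zeta E}-\mathbf 1_E|=1$ almost everywhere, the supremum of
  the left-hand side over all such $\psi$ is $\int_A(hb/r)\dd w$.
\end{proof}

The lower bound is almost attained. Our competitors come from the random
polynomials of Kostlan~\cite{Kos}. The level sets of their arguments are, at
most points of the sphere, at an angle of order $k^{-1/2}$ to the contact
structure. This effect is familiar from the work of Donaldson~\cite{Don} on
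symplectic submanifolds and of Giroux~\cite{Gir} on open books.

\begin{lemma}\label{lem:upper}
  There is an admissible set $E$ with $\Per(E)\leq m_0(A)+C(\log k)^2$.
\end{lemma}
\begin{proof}
  With independent standard complex Gaussian random variables $c_\alpha$, set
  \begin{displaymath}
    P(x)=\sum_{|\alpha|=k}c_\alpha\sqrt{\frac{k!}{\alpha!}}\;x^\alpha
    \qquad\text{for }x\in\CC^n\;.
  \end{displaymath}
  The covariance of $P$ is $(\sum_jx_j\bar y_j)^k$, and so its law is
  unitarily invariant. On $S^{2n-1}\setminus\{P=0\}$, we write
  \begin{displaymath}
    \db\arg P=k\eta+\beta\;.
  \end{displaymath}
  By homogeneity, $\beta$ vanishes on the vector field $\ii x$. At the point
  $(1,0,\dots,0)$, we have $P=a_1$ and $\pt_jP=\sqrt k\,a_j$ for $j\geq 2$,
  where $a_1,\dots,a_n$ are distinct coefficients $c_\alpha$. It follows that
  at every point of the sphere, $|\beta|$ has the law of $\sqrt k\,W$, where
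  \begin{displaymath}
    W^2=\frac{|a_2|^2+\dots+|a_n|^2}{|a_1|^2}\;.
  \end{displaymath}
  From $\mathbb P(|a_1|^2<s)\leq s$, we get $\mathbb P(W>y)\leq(n-1)y^{-2}$.
  Hence, for all $a>0$,
  \begin{equation}\label{eq:tail}
    \mathbb E\min\left\{W,\frac{W^2}{a}\right\}
    =\int_0^a\frac{2y}{a}\,\mathbb P(W>y)\dd y
    +\int_a^\infty\mathbb P(W>y)\dd y
    \leq C\,\frac{\log(2+a)}{1+a}\;.
  \end{equation}

  Define $\Phi\colon A\to S^{2n-1}$ by
  \begin{displaymath}
    \Phi_j(w)=\frac{w_j}{r}\sqrt{1-\rho^2+\lambda_jr^2}\;.
  \end{displaymath}
  For $\Lambda=I$, this is the radial projection. In general,
  $|\Phi|^2=1-\rho^2+\rho^2=1$, and $\Phi$ commutes with the rotations. The
  radicands are bounded away from zero on $A$, so that $|\db\Phi|\leq C/r$. We
  identify one-forms on $A$ with vectors. Then
  \begin{displaymath}
    \xi_0=\Phi^\ast\eta=\ii\Lambda w+\frac{1-\rho^2}{r}\,e
    \quad\text{satisfies}\quad
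    (\xi_0)_e=\frac1r\quad\text{and}\quad T\xi_0=0\;,
  \end{displaymath}
  whilst $\xi_1=\Phi^\ast\beta$ satisfies $(\xi_1)_e=0$, $T\xi_1=\xi_1$ and
  $|\xi_1|\leq C(|\beta|\circ\Phi)/r$. For
  $\xi=\db\arg(P\circ\Phi)=k\xi_0+\xi_1$, we deduce from~\eqref{eq:F} that
  \begin{displaymath}
    0\leq F(w,\xi)-\frac{kb}{r}
    =\sqrt{\frac{k^2b^2}{r^2}+|\xi_1|^2}-\frac{kb}{r}
    \leq\min\left\{|\xi_1|,\frac{r|\xi_1|^2}{kb}\right\}\;.
  \end{displaymath}
  We use $b\geq1-\rho$ and apply~\eqref{eq:tail} with $a=\sqrt k(1-\rho)$. By
  homogeneity, the image of $r^{-1}\db w$ under $\rho$ is a constant multiple
  of $\rho^{2n-2}\db\rho$. Therefore,
  \begin{equation}\label{eq:expect}
    \mathbb E\int_A\left(F(w,\xi)-\frac{kb}{r}\right)\db w
    \leq C\int_0^1\frac{\sqrt k\,\log k}{1+\sqrt k(1-\rho)}\dd\rho
    \leq C(\log k)^2\;.
  \end{equation}

  For every $w\in A$, the linear map $(c_\alpha)\mapsto P(\Phi(w))$ is onto
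  $\CC$. By parametric transversality, zero is almost surely a regular value
  of $P\circ\Phi$. We fix a polynomial with this property for which the
  integral in~\eqref{eq:expect} is at most $C(\log k)^2$. The sets
  \begin{displaymath}
    E_\theta=\left\{w\in A:
      \operatorname{Im}\left(\ee^{-\ii\theta}P(\Phi(w))\right)>0\right\}
  \end{displaymath}
  have smooth boundary in $A$ for almost every $\theta$, by Sard's theorem.
  They are then admissible, because $P(\Phi(\zeta w))=-P(\Phi(w))$. Up to a
  submanifold of codimension two, the boundary of $E_\theta$ is the set where
  $\arg(P\circ\Phi)=\theta$ modulo $\pi$. The Euclidean coarea formula yields
  \begin{displaymath}
    \frac1\pi\int_0^\pi\Per(E_\theta)\dd\theta
    =\frac1\pi\int_AF(w,\xi)\dd w\leq m_0(A)+C(\log k)^2\;,
  \end{displaymath}
  and we take $E=E_\theta$ for a suitable $\theta$.
\end{proof}

We use the following classical regularity theorem, see Federer~\cite{Fed} and
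Simon~\cite[Section~37]{Sim}. Suppose that a set minimises perimeter in a
neighbourhood of each point of a smooth Riemannian manifold of dimension $d$.
Then its reduced boundary $\Sigma$ is a smooth embedded minimal hypersurface.
The set $Z=\overline\Sigma\setminus\Sigma$ is closed, it is empty for
$d\leq7$, and it has Hausdorff dimension at most $d-8$ otherwise.

\begin{proof}[Proof of Proposition~\ref{prop:sigma}]
  Admissibility is preserved under convergence in $L^1_{\mathrm{loc}}(A)$ with
  bounded perimeter. By compactness for sets of locally finite perimeter and
  lower semicontinuity, $\Per$ has a minimiser $E$ among admissible sets. No
  boundary condition is imposed.

  Every point of $A$ is the centre of a ball $B\Subset A$ whose $2k$ images
  $\zeta^jB$ are disjoint. Let $E'$ be a set of locally finite perimeter which
  agrees with $E$ outside a compact subset of $B$. In each $\zeta^jB$, replace
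  $E$ by $\zeta^jE'$ if $j$ is even and by the complement of $\zeta^jE'$ if $j$
  is odd. The resulting set is admissible. By the symmetries of $F$, its
  perimeter is $\Per(E)+2k(\Per(E')-\Per(E))$. Hence, $E$ minimises perimeter
  in $B$ without any constraint, and the regularity theorem applies to
  $\Sigma=\pt^\ast E$ with $d=2n$.

  By~\eqref{eq:F}, we have $b|\nu_e|=\sqrt{1-\tau^2}\,F(w,\nu)$.
  Lemma~\ref{lem:lower} and Lemma~\ref{lem:upper} thus give
  \begin{displaymath}
    \int h\dd m_0\leq\int h\sqrt{1-\tau^2}\dd m
    \quad\text{and}\quad m(\Sigma)\leq m_0(A)+C(\log k)^2\;.
  \end{displaymath}
  The lower bound in~\eqref{eq:density} follows, and applying it to $1-h$
  gives the upper bound. Taking $h=1$ and using
  $\tau^2\leq2(1-\sqrt{1-\tau^2})$, we obtain~\eqref{eq:tilt}.

  It remains to approximate a Lipschitz function $\psi\colon A\to[0,1]$ with
  compact support $K$. Comparing $E$ with $E\setminus B(w,s)$ shows that
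  $\Haus^{2n-1}(\Sigma\cap B(w,s))\leq C_Ks^{2n-1}$ for $w\in K$ and all
  sufficiently small $s$. Since $\Haus^{2n-3}(Z)=0$, we can cover $Z\cap K$ by
  finitely many balls $B(w_i,s_i)$ with $w_i\in K$ and with $\sum_is_i^{2n-3}$
  arbitrarily small. Let
  \begin{displaymath}
    \kappa(w)=\min\left\{1,\ \min_i\left(\frac{|w-w_i|}{s_i}-1\right)_+\right\}\;.
  \end{displaymath}
  Then $\kappa\psi$ is Lipschitz with compact support in $\Sigma$, and
  \begin{displaymath}
    \int_\Sigma\left((1-\kappa)^2+|\db\kappa|^2\right)\db\Haus^{2n-1}
    \leq C_K'\sum_is_i^{2n-3}\;.
  \end{displaymath}
  Thus, $\kappa\psi$ is arbitrarily close to $\psi$ in $W^{1,2}(\Sigma)$. We
  conclude by mollifying $\kappa\psi$ on the smooth manifold $\Sigma$.
\end{proof}

From now on, $\Sigma$ is the hypersurface from Proposition~\ref{prop:sigma}
and $S$ is the associated hypersurface in $\Heis_\Lambda$, which is minimal by
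Lemma~\ref{lem:reduce}. We take $k$ to be large and set
\begin{displaymath}
  \delta=\frac{\log k}{\sqrt k}\;,\qquad\text{so that}\qquad
  (\log k)^2=k\delta^2\;.
\end{displaymath}
The next lemma says that $S$ can be cut near $\rho=0$ and $\rho=1$ at small
cost.

\begin{lemma}\label{lem:cutoff}
  For every $p\in[1,2]$, there is $\phi\in C_c^\infty(\Sigma)$ with values in
  $[0,1]$ such that
  \begin{displaymath}
    ck\leq m\left(\{\phi\geq\tfrac34\}\right)\leq m(\Sigma)\leq Ck
    \quad\text{and}\quad
    \int|\nabla_S\phi|^p\dd m\leq Ck\,\delta^{1-p}(\delta+\eps)\;.
  \end{displaymath}
  If $\eps=0$ and $p=2$, the last bound can be replaced by $Ck/\log k$.
\end{lemma}
\begin{proof}
  Let $\ell=\min\{\rho,1-\rho\}$. We have
  $1-\rho^2\leq b\leq1-\rho^2+C\eps$. Since $n\geq2$, we also have
  $(1-\rho^2)\rho^{2n-2}\leq2\ell$. It follows from~\eqref{eq:density} that
  $m(\{\ell\geq\frac14\})\geq ck$ and that, for bounded Borel functions
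  $h\geq0$,
  \begin{equation}\label{eq:radial}
    \int h(\ell)\dd m\leq Ck\int_0^{1/2}h(s)(s+\eps)\dd s
    +Ck\delta^2\sup h\;.
  \end{equation}
  In particular, $m(\Sigma)\leq Ck$. Let $\psi\colon[0,\frac12]\to[0,1]$ be a
  Lipschitz function which vanishes near zero and equals one on
  $[\frac14,\frac12]$. The approximation in Proposition~\ref{prop:sigma} and
  Lemma~\ref{lem:reduce} provide $\phi\in C_c^\infty(\Sigma)$ with values in
  $[0,1]$ such that
  \begin{displaymath}
    m\left(\{\phi\geq\tfrac34\}\right)\geq ck\quad\text{and}\quad
    \int|\nabla_S\phi|^p\dd m\leq1+C\int|\psi'(\ell)|^p\dd m\;.
  \end{displaymath}
  For the first claim, let $\psi$ increase linearly from zero to one on
  $[\delta,2\delta]$ and apply~\eqref{eq:radial}. For the second claim, let
  $\psi$ increase from zero to one on $[k^{-1/4},\frac14]$, linearly in
  $\log s$. Then $|\psi'(s)|\leq C/(s\log k)$, and~\eqref{eq:radial} bounds the
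  last integral by $Ck/\log k+C\sqrt k$.
\end{proof}

\section{Failure of Sobolev and isoperimetric inequalities}\label{sec:fail}
We first consider the Heisenberg group $\Heis^n$ and its Riemannian
approximations, and we then pass to general Carnot groups and sub-Riemannian
manifolds.

\subsection{Minimal hypersurfaces in Heisenberg groups}
Let $\Lambda=I$. Fix a function $\chi\in C_c^\infty(-1,1)$ with values in
$[0,1]$ which equals one on $[-\frac12,\frac12]$. For $L\in(0,1]$ and $\phi$
from Lemma~\ref{lem:cutoff}, the function $f=\phi\,\chi(t/L)$ belongs to
$C_c^\infty(S\cap B_1)$. Since $\mu_\eps=m\otimes\db t$, it satisfies
\begin{equation}\label{eq:mass}
  ckL\leq\mu_\eps\left(\{f\geq\tfrac34\}\right)
  \leq\mu_\eps(\operatorname{supp}f)\leq CkL
\end{equation}
and
\begin{equation}\label{eq:energy}
  \int_S|\nabla_Sf|^p\dd\mu_\eps
  \leq CL\int|\nabla_S\phi|^p\dd m+CL^{1-p}\int|\nabla_St|^p\dd m\;.
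\end{equation}

Take $p=1$ and $L=1$. By~\eqref{eq:tilt} and the Cauchy--Schwarz inequality,
$\int\tau\dd m\leq Ck\delta$. Applying~\eqref{eq:density} to
$h=2\eps r/b\leq1$ gives $\int h\dd m\leq Ck(\eps+\delta^2)$. Together
with~\eqref{eq:gradt} and Lemma~\ref{lem:cutoff}, this shows that
\begin{equation}\label{eq:L1}
  \int_S|\nabla_Sf|\dd\mu_\eps\leq Ck(\delta+\eps)\;.
\end{equation}
By~\eqref{eq:coareaS} and Sard's theorem, $f$ has a regular value
$a\in(\frac14,\frac12)$ such that the compact domain
$D=\{f\geq a\}\subset S\cap B_1$ satisfies
\begin{equation}\label{eq:domain}
  ck\leq\mu_\eps(D)\leq Ck\quad\text{and}\quad
  \sigma_\eps(\pt D)\leq Ck(\delta+\eps)\;.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $\eps=0$ and $S_k=S\cap B_1$. Part~(i) is~\eqref{eq:domain}.

  By~\eqref{eq:gradt}, \eqref{eq:tilt} and H\"older's inequality, we have
  $\int|\nabla_St|^p\dd m\leq Ck\delta^p$ for $p\in[1,2]$. With
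  $L=\delta^{2-2/p}$, both terms on the right of~\eqref{eq:energy} are at most
  $CkL\delta^{2-p}$. Using~\eqref{eq:mass}, we obtain
  \begin{displaymath}
    \frac{\|\nabla_Sf\|_{L^p(\mu)}}{\|f\|_{L^{p^\ast}(\mu)}}
    \leq C(kL)^{\frac1{2n+1}}\,\delta^{\frac2p-1}
    \leq Ck^{\frac12-\frac{2n}{(2n+1)p}}\log k\;.
  \end{displaymath}
  The exponent of $k$ is negative for $p<\frac{4n}{2n+1}$, which proves~(ii).

  For~(iii), take $p=2$, $L=1$ and the second function from
  Lemma~\ref{lem:cutoff}. Then
  \begin{displaymath}
    -\int_Sf\Delta f\dd\mu=\int_S|\nabla_Sf|^2\dd\mu
    \leq\frac{Ck}{\log k}+C(\log k)^2\;,
  \end{displaymath}
  whereas $\int_Sf^2\dd\mu\geq ck$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:riem}]
  The generator $V$ of the dilations $\dil_R(z,t)=(Rz,R^2t)$ satisfies
  \begin{displaymath}
    \mathcal L_V\overline g^1=2|\db z|^2+4\,\omega\otimes\omega
    \geq2\overline g^1\quad\text{and}\quad
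    \overline g^1(V,V)=|z|^2+4t^2\;.
  \end{displaymath}
  Its tangential divergence along any hypersurface is therefore at least $2n$.
  For a compact minimal hypersurface $D\subset B_R$, the divergence theorem
  gives $2n|D|\leq\sqrt5\,R^2|\pt D|$, which implies the first claim.

  For large $R$, choose $\eps=1/R$ and $k=\lceil R^2(\log R)^2\rceil$, so that
  $\delta\leq C/R$. Let $D$ be as in~\eqref{eq:domain}. Since
  $\dil_R^\ast\overline g^1=R^2\,\overline g^\eps$, the hypersurface
  $D'=\dil_R(D)\subset B_R$ is minimal for $\overline g^1$, and
  \begin{displaymath}
    |D'|=R^{2n+1}\mu_\eps(D)\;,\qquad
    |\pt D'|=R^{2n}\sigma_\eps(\pt D)\leq CkR^{2n-1}\;.
  \end{displaymath}
  This gives the stated bounds. They imply that
  \begin{displaymath}
    \frac{|D'|^{\frac{2n-1}{2n}}}{|\pt D'|}\geq cR^2|D'|^{-\frac1{2n}}
    \geq cR^{1-\frac3{2n}}(\log R)^{-\frac1n}\;,
  \end{displaymath}
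  which is unbounded for $n\geq2$.
\end{proof}

\subsection{Closed hypersurfaces in Heisenberg groups}
We join two nearby copies of a domain in $S$ along their boundaries. The fold
contributes a total mean curvature which is controlled by the horizontal
measure of the boundary.

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
  Let $\Lambda=I$ and $\eps=0$, fix $k$, and let $f$ be the function
  in~\eqref{eq:L1}. Extend $N$ to a horizontal vector field near
  $\operatorname{supp}f$. Its flow defines tubular coordinates $(x,s)$, with
  $x$ in a relatively compact neighbourhood of $\operatorname{supp}f$ in $S$.
  In these coordinates, Lebesgue measure is $(1+O(s))\dd s\dd\mu(x)$. We extend
  $f$ independently of $s$. Along $S$, we then have $\nabla s=N$ and
  $\nabla f=\nabla_Sf$.

  For small $h>0$, set $u=f-s^2/h^2$. For almost every
  $a\in(\frac14,\frac12)$, the level set $S^a=\{u=a\}$ is a closed hypersurface
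  in $B_1\cap\{|s|\leq h\}$. Above $\{f\geq\frac34\}$, it consists of the two
  graphs $s=\pm h\sqrt{f-a}$, which converge smoothly to $S$ as $h\to0$,
  uniformly in $a$. Hence, $\mu(S^a)\geq ck$ for small $h$,
  by~\eqref{eq:mass}.

  Let $\nabla^2$ denote the matrix of second derivatives in the horizontal
  frame, and let $\operatorname{tr}'$ be the trace over the orthogonal
  complement of $\nabla u$. Where $\nabla u\neq0$, the mean curvature of the
  level sets of $u$ satisfies
  \begin{displaymath}
    H|\nabla u|=\operatorname{tr}'\nabla^2u
    =\operatorname{tr}'\nabla^2f-\frac{2s}{h^2}\operatorname{tr}'\nabla^2s
    -\frac{2}{h^2}\,\frac{|\nabla s\wedge\nabla f|^2}{|\nabla u|^2}\;.
  \end{displaymath}
  We integrate the absolute values of the three terms over
  $\{|s|\leq h,\ \nabla u\neq0\}$ and let $h\to0$. The first integral is
  $O(h)$.

  In the second integral, we substitute $s=hy$, which makes the integrand
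  bounded. For $y\neq0$, the direction of $\nabla u$ tends to $\pm N$, and so
  $\operatorname{tr}'\nabla^2s$ tends to the mean curvature of $S$, which is
  zero. Thus, the second integral tends to zero.

  In the third integral, we substitute $s=h^2y$. The integrand becomes
  \begin{displaymath}
    \frac{2\,|\nabla s\wedge\nabla f|^2}{|\nabla f-2y\nabla s|^2}\;.
  \end{displaymath}
  It is at most $2|\nabla s|^2$, and it is $O(y^{-2})$ for large $|y|$,
  uniformly in $h$. By dominated convergence, the third integral tends to
  \begin{displaymath}
    \int_S\int_\R\frac{2|\nabla_Sf|^2}{|\nabla_Sf|^2+4y^2}\dd y\dd\mu
    =\pi\int_S|\nabla_Sf|\dd\mu\;.
  \end{displaymath}
  From~\eqref{eq:coarea} and~\eqref{eq:L1}, we conclude that for small $h$,
  \begin{displaymath}
    \int_{1/4}^{1/2}\int_{S^a}|H|\dd\mu\dd a\leq C\sqrt k\log k\;.
  \end{displaymath}
  We take $S_k'=S^a$ for a suitable regular value $a$.
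\end{proof}

\subsection{Carnot groups and sub-Riemannian manifolds}
Every non-abelian Carnot group has a quotient of the form $\Heis_\Lambda$, and
we pull back our hypersurfaces.

\begin{proof}[Proof of Theorem~\ref{thm:carnot}]
  The abelian case is the theorem of Michael and Simon~\cite{MS}. Let $G$ be a
  non-abelian Carnot group with layers $V_1,V_2,\dots$, and let $\vartheta$ be
  a non-zero linear form on $V_2$. The skew-symmetric form
  $\vartheta([\cdot,\cdot])$ on $V_1$ is non-zero. Therefore, $V_1$ has an
  orthonormal basis consisting of $X_1,Y_1,\dots,X_n,Y_n$ with $n\geq1$ and of
  vectors in the kernel of this form, such that the only non-zero pairings are
  $\vartheta([X_j,Y_j])=\lambda_j>0$. We rescale $\vartheta$ so that
  $\lambda_1=1$.

  Consider the linear map which sends $X_j,Y_j$ to the vector fields of the
  same name on $\Heis_\Lambda$, sends $v\in V_2$ to $\vartheta(v)\pt_t$, and
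  annihilates the remaining basis vectors and the higher layers. It is a
  homomorphism of Lie algebras. In suitable exponential coordinates, the
  induced group homomorphism is the projection $\Pi(z,t,x')=(z,t)$, and the
  coordinates $(t,x')$ have total weight $Q-2n$.

  Let $\eps=0$. For $n\geq2$, take $S$, $m$ and $\phi$ from
  Lemma~\ref{lem:cutoff} with $p=1$. For $n=1$, take them from
  Example~\ref{ex:helicoid}. The left-invariant horizontal frame of $G$ is
  divergence free, and $\Pi$ maps it to the frame of $\Heis_\Lambda$
  supplemented by zero vector fields. By~\eqref{eq:defs}, the hypersurface
  $\widetilde S=\Pi^{-1}(S)$ is minimal and has no characteristic points. Its
  measure is $m\otimes\db t\otimes\db x'$, and
  $|\nabla_{\widetilde S}(\phi\circ\Pi)|=|\nabla_S\phi|\circ\Pi$.

  Fix $\chi\in C_c^\infty(G)$ with values in $[0,1]$ which equals one near the
  identity, and set $f=(\phi\circ\Pi)(\chi\circ\dil_{1/R})$. The horizontal
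  gradient of the second factor is at most $C/R$, and $z$ is bounded on
  $\widetilde S$. For large $R$, we thus have
  \begin{align*}
    \mu\left(\{f\geq\tfrac34\}\right)
    &\geq cR^{Q-2n}\,m\left(\{\phi\geq\tfrac34\}\right)\;,\\
    \int_{\widetilde S}|\nabla_{\widetilde S}f|\dd\mu
    &\leq CR^{Q-2n}\int\left(|\nabla_S\phi|+\frac1R\right)\db m\;.
  \end{align*}
  If $n\geq2$, we choose $R=\sqrt k$. Then~\eqref{eq:MS} would give
  \begin{displaymath}
    R^{(Q-2n+2)\frac{Q-2}{Q-1}}\leq CR^{Q-2n+1}\log R\;.
  \end{displaymath}
  The exponent on the left exceeds the one on the right by
  $\frac{2n-3}{Q-1}>0$, which is a contradiction as $k\to\infty$. If $n=1$, we
  choose $\delta=1/R$ in Example~\ref{ex:helicoid}. Then~\eqref{eq:MS} would
  give $R^{(Q-2)^2/(Q-1)}\leq CR^{Q-3}$, where the exponents differ by
  $\frac1{Q-1}>0$. This proves the first part.

  For the second part, we use the nilpotent approximation at a point of $U$,
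  see Bella\"iche~\cite{Bel}. Let $(X_i)$ be a local orthonormal frame for
  $\distr$. In privileged coordinates and as $s\to0$, the vector fields
  $s\dil_s^\ast X_i$ converge smoothly on compact sets to an orthonormal
  left-invariant horizontal frame of a Carnot group $G$ of homogeneous
  dimension $Q$. Likewise, $s^{-Q}\dil_s^\ast\Omega$ converges to a Haar volume
  form. The group $G$ is non-abelian because $\distr\neq TM$.

  Suppose that the inequality with $1+|H|$ holds in $U$. Let $S\subset G$ be a
  hypersurface without characteristic points and let $f\in C_c^\infty(S)$.
  After shrinking $S$ to a relatively compact neighbourhood of
  $\operatorname{supp}f$, the hypersurface $\dil_s(S)$ lies in $U$ and has no
  characteristic points for small $s$. The inequality for $f\circ\dil_{1/s}$,
  divided by $s^{Q-2}$, is the inequality for $f$ on $S$ in the rescaled
  structure, with $s+|H|$ in place of $1+|H|$. The density of $\mu$, the
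  function $|\nabla_Sf|$ and the mean curvature converge uniformly on
  $\operatorname{supp}f$ as $s\to0$. Hence, $G$ supports a Michael--Simon
  inequality, which contradicts the first part.
\end{proof}

\begin{remark}
  Our hypersurfaces minimise area only under a symmetry constraint, and we do
  not claim that they are stable in $\Heis^n$. The construction does not decide
  the $L^p$ Sobolev inequality on minimal hypersurfaces in $\Heis^n$ for
  $p\geq\frac{4n}{2n+1}$. Nor does it decide whether~\eqref{eq:mono} holds with
  some constant for minimal hypersurfaces which are properly embedded in $B_R$.
\end{remark}

\end{document}
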